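\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.08in]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathcal G}
\newcommand{\Y}{\mathcal Y}
\newcommand{\tO}{\widetilde O}
\newcommand{\LB}{\mathrm{LB}}
\newcommand{\dd}{\,\mathrm d}

\title{A polynomial-time algorithm for the random\\ symmetric travelling salesman problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Give the edges of the complete undirected graph independent uniform costs. We prove that an exactly optimal travelling salesman tour can be found in randomized polynomial time, with probability tending to one. We also prove that the linear program with subtour and blossom inequalities has integrality gap at most \(n^{-3/2}(\log n)^{O(1)}\), with the same probability. The proof starts from an exact density for extremal dual potentials of the fractional \(2\)-factor problem. This density shows that tight alternating paths behave like random walks, up to logarithmic factors. All competitive \(2\)-factors then differ only on polylogarithmically many long paths, and the rest of the solution connects these paths through an almost uniform random pairing. Finally, logarithmically many random parity equations separate the optimal tour from every cheaper \(2\)-factor.
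\end{abstract}

\section{Introduction}

Let the edges of \(K_n\) carry independent \({\rm Unif}[0,1]\) costs \(Y_e\). The mean-field travelling salesman problem asks for a Hamilton cycle, or tour, attaining
\[
 T_n=\min_H\sum_{e\in H}Y_e .
\]
The limit of \(T_n\) is known. Whether the minimizer can be found efficiently has remained open. We show that it can.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that halts in time \(n^{O(1)}\) on every input and, for independent uniform costs, returns a tour of cost exactly \(T_n\) with probability \(1-o(1)\).
\end{theorem}

Let \(R_n\) be the value of the linear relaxation given by the degree equations, the bounds \(0\le x_e\le1\), the subtour elimination inequalities and the blossom inequalities of Edmonds \cite{Edmonds}.

\begin{theorem}\label{thm:gap}
There is a constant \(C\) such that, with probability \(1-o(1)\),
\[
 T_n-R_n\le n^{-3/2}(\log n)^C .
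\]
\end{theorem}

Both results hold for every cost law on \([0,\infty)\) with density \(1+O(t)\) as \(t\downarrow0\). The algorithm is of Monte Carlo type: it does not certify its answer. The exponent in its running time is large, and we do not compute it.

\subsection{AI disclosure}

The proofs and the text were produced by an AI model. They have not been tested numerically or checked by a human reader.

\subsection{History of the problem}

Exact algorithms for random costs have mostly been studied in the asymmetric problem, where the natural relaxation is the assignment problem. Bellmore and Malone \cite{BM} argued that branch and bound should run in polynomial expected time, but their argument had a gap. Karp \cite{Karp} showed that patching an optimal assignment gives an asymptotically optimal tour, and Dyer and Frieze \cite{DF} sharpened the error. Frieze and Sorkin \cite{FS} obtained an exact algorithm with running time \(\exp(n^{1/2+o(1)})\). Bell and Frieze \cite{BF} announced a quasi-polynomial bound and later reported an error in its proof; see \cite{DA}. Very recently D'Ambrosio \cite{DA} solved the asymmetric problem in polynomial expected time, improving on a high-probability polynomial bound cited there.

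For the symmetric problem, the known results concern the value. M\'ezard and Parisi \cite{MP} and Krauth and M\'ezard \cite{KM} studied it by the replica and cavity methods. Frieze \cite{Frieze} proved that \(T_n\) is within \(o(1)\) of the cheapest \(2\)-factor, and W\"astlund \cite{Wastlund} identified the limit. Bell and Frieze \cite{BF} raise the possibility that the symmetric problem can be solved in polynomial time with high probability. We know of no published exact algorithm for this model that improves on the worst-case bounds, of which the most recent have the form \(2^{n^{1-o(1)}}\); see \cite{WRI}.

Two tools of the asymmetric theory are missing here. There are no columns to relabel, so the cycle structure is not independent of the costs. There is also no bipartition, so the degree relaxation is fractional and its duals are not given by a shortest-path tree.

Our starting point is Mordant's proof of the central limit theorem for random assignment \cite{Mordant}. It selects an extremal dual potential and changes variables from the tight costs to that potential. Conditioning on an optimal basis is an older idea \cite{DFM}. We extend the change of variables to the nonbipartite setting and apply it one path at a time. The resulting process resembles the random-walk construction of a uniform tree \cite{Aldous}. The last part of the proof borrows parity hashing from Valiant and Vazirani \cite{VV}, sparse parities from Kushilevitz, Ostrovsky and Rabani \cite{KOR}, and the idea of running time backwards from Seidel \cite{Seidel}.

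\subsection{Proof outline and strategy}

We multiply all costs by \(n\), so that the relevant edges have costs of order one. Let \(x\) be the optimal fractional \(2\)-factor. Section~\ref{sec:LP} shows that a bounded change in the combinatorial description of \(x\) and its dual alters the probability of that description by a known power of \(n\), up to logarithms.

Maximizing one dual variable makes an alternating path tight. Section~\ref{sec:chart} proves that each new edge on such a path goes to an almost uniform vertex. The birthday problem then makes these paths about \(\sqrt n\) long.

Section~\ref{sec:kernel} charges the short cycles of \(x\) to the dual, which gives a lower bound \(\LB\). It then builds a \emph{kernel} of polylogarithmically many tight paths. Every tour whose cost is within \(n^{-1/2}(\log n)^{O(1)}\) of \(\LB\) agrees with \(x\) outside the kernel. Section~\ref{sec:pairing} shows that the rest of \(x\) joins the kernel vertices by a pairing that is uniform up to a polylogarithmic density. This replaces the relabelling of columns.

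Exhaustive search of the kernel would take quasi-polynomial time. Section~\ref{sec:family} proves two facts about families of matchings under a random pairing. First, a sufficiently rich family contains a tour. Second, with inverse-polynomial probability the best tour is the best of all solutions to a random system of \(O(\log n)\) parity equations. Matching problems with that many equations can be solved by Pfaffians. Section~\ref{sec:end} assembles the proof.

\paragraph{Conventions.}
Until the last subsection, the costs \(c_e\) are independent with density
\[
 \varphi(t)=n^{-1}e^{-t/n}\mathbf 1_{\{t\ge0\}} .
\]
We write \emph{whp} for ``with probability \(1-o(1)\)''. A \emph{polylogarithm} is a fixed power of \(\log n\). The letter \(\lambda\ge\log n\) denotes a polylogarithm with an absolute exponent, which we enlarge finitely many times in Sections~\ref{sec:LP} and~\ref{sec:chart}. The notation \(\tO\) hides polylogarithms that may depend on parameters chosen earlier. Chernoff bounds are applied to adapted sequences whose conditional probabilities are bounded.

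\section{The relaxation and its dual potentials}\label{sec:LP}

\subsection{Complementary slackness}

Let \(x\) be the almost surely unique solution of
\[
 \min\Bigl\{\sum_ec_ex_e:\ \sum_{e\ni v}x_e=2\ \text{ for all }v,\quad 0\le x_e\le1\Bigr\}.
\]
Its entries lie in \(\{0,\frac12,1\}\), and the \emph{half-edges} form vertex-disjoint odd cycles \cite{Balinski}. We call these \emph{half-cycles} and write \(V_{1/2}\) for their vertex set. Their number is even, since \(\sum_ex_e=n\).

An edge is \emph{used} if \(x_e=1\) and \emph{unused} if \(x_e=0\). Its sign \(s_e\) is \(-1\) if it is used and \(+1\) otherwise. The used edges form cycles, called \emph{subtours}, and paths with ends in \(V_{1/2}\). The \emph{used distance} is distance along used edges, and \(N_j(A)\) is the set of vertices within used distance \(j\) of \(A\).

Optimality of \(x\) is equivalent to the existence of a \emph{potential} \(u\in\R^n\) such that
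\begin{equation}\label{eq:CS}
 c_{ab}=u_a+u_b\ \text{ on half-edges},\qquad
 s_{ab}(c_{ab}-u_a-u_b)\ge0\ \text{ elsewhere}.
\end{equation}
For every potential and every fractional \(2\)-factor \(F\),
\begin{equation}\label{eq:excess}
 c(F)-c(x)=\sum_{e=ab}|c_e-u_a-u_b|\,|F_e-x_e| .
\end{equation}

\begin{lemma}[Size of the potentials]\label{lem:good}
There is an event \(\G\) with \(\Pp(\G^c)\le n^{-100}\) on which the following hold. Every vertex meets at least seven edges of cost at most \(C\log n\), and at most \(2\log^3n\) edges of cost at most \(\log^3n\). Every \(u\) that satisfies \eqref{eq:CS} except on at most two unused edges obeys
\[
 \max_v|u_v|\le C\log^2n,\qquad \sum_vu_v^+\le Cn\log\log n .
\]
\end{lemma}

\begin{proof}
Put \(\kappa=C\log n\). Chernoff and union bounds give the upper bound on degrees, together with two expansion properties. Every set \(A\) with \(|A|\le n/20\) has at least \(7|A|\) neighbours through edges of cost at most \(\kappa\). For each integer \(1\le t\le\log^3n\), any two sets of sizes at least \(Cn/t\) and \(n/2\) are joined by more than \(2n\) edges of cost below \(t\).

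Let \(U_t=\{v:u_v\ge t\}\). Since \(u_a+u_b>0\) on the support of \(x\), the degree equations give
\begin{equation}\label{eq:hall}
 |U_t|\ge|\{v:u_v\le-t\}|\qquad(t\ge0).
\end{equation}
In particular \(|U_0|\ge n/2\). At most \(n+2\) edges satisfy \(c_{ab}<u_a+u_b\), so \(|U_t|\le Cn/t\). At most four such edges meet any vertex. Hence, for \(t\ge2\kappa\), at least \(3|U_t|\) vertices have potential at most \(\kappa-t\), and \eqref{eq:hall} gives \(|U_{t-\kappa}|\ge3|U_t|\). This bounds \(\max u\), and \eqref{eq:hall} then bounds \(\min u\). Summing \(|U_t|\le Cn/t\) proves the last assertion.
\end{proof}

We shall reveal information sequentially. A history is \emph{regular} if, given that history, \(\G^c\) has probability at most \(n^{-10}\). By Doob's inequality, all histories along a given filtration are regular with probability at least \(1-n^{-90}\). Conditional estimates below are asserted at regular histories.

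\subsection{Frames and local changes}

A \emph{frame} \(\Phi\) consists of a set \(W\) of at most \(n^{0.99}\) \emph{fixed} vertices, a set \(B\) of \emph{tight} edges inside \(W\), and a sign \(s_e\) and a \emph{bonus} \(\zeta_e\ge0\) for every edge. When \(B\) has bounded degrees we allow \(W\) to have any size. Each vertex meets at most two nontight edges of sign \(-1\), which we again call used. A nontight unused edge \(vw\) has bonus \(\gamma_v+\gamma_w\), for some numbers \(\gamma_v\ge0\). For \(e=ab\), put
\[
 \theta_e(u)=u_a+u_b+s_e\zeta_e,\qquad r_e(u)=s_e\{c_e-\theta_e(u)\}.
\]
We call \(r_e\) the \emph{slack}. An \emph{extension} of \(u_W\in\R^W\) is a vector \(u\in\R^n\) that agrees with \(u_W\) on \(W\) and has \(r_e(u)\ge0\) for all \(e\notin B\). Define
\[
 \nu(\Phi)=\int_{\R^W}\prod_{e\in B}\varphi(\theta_e)\;
 \Pp(u_W\text{ has an extension})\dd u_W .
\]
An extension is \emph{moderate} if all \(|u_v|\) and all bonuses are at most \(C\log^2n\), and \(\sum_v(u_v^++\gamma_v)\le Cn\log\log n\). Define \(\nu^\circ(\Phi)\) like \(\nu(\Phi)\), with the further requirement that every extension be moderate. Let \(e(\Phi)\) be the number of edges that are tight or used.

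A \emph{local change} takes place at a set \(X\) of at most \(200\) vertices. Vertices of \(X\) may enter or leave \(W\). Edges inside \(X\) may enter or leave \(B\). Bonuses of edges meeting \(X\) may change by at most \(2\). In frames without bonuses, edges inside \(X\) may also change sign.

\begin{lemma}[Local comparison]\label{lem:local}
If \(\Phi'\) is obtained from \(\Phi\) by a local change, then
\[
 n^{e(\Phi)}\nu^\circ(\Phi)\le\lambda\,n^{e(\Phi')}\nu(\Phi').
\]
\end{lemma}

\begin{proof}
Cover the event defining \(\nu^\circ(\Phi)\) by polylogarithmically many cases, according to integers \(m_v\) such that some extension has \(u_v\in[m_v,m_v+1)\) for all \(v\in X\). Fix a case, and call \(v\in X\) \emph{low} if \(m_v<-\gamma_v\).

The \emph{outer variables} are the potentials on \(W\setminus X\), the nontight costs not meeting \(X\), and the costs of nontight unused edges that leave \(X\) from a vertex that is not low. Let \(E\) be the set of their values compatible with our case. Among the other variables, each tight edge contributes at most \(1/n\) to \(\nu^\circ(\Phi)\). Each of the boundedly many nontight used edges contributes \(O(\log^2n/n)\). Everything else contributes at most one.

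For a point of \(E\), choose a moderate extension witnessing it, and keep this extension outside \(X\). For \(v\in X\), allow any
\[
 u'_v\in\max(m_v,-\gamma_v)+[10,11].
\]
Every edge meeting \(X\) that is tight or used in \(\Phi'\) now has \(1\le\theta_e\le O(\log^2n)\). Indeed, either it had \(\theta_e\ge0\) before and an end has risen by at least \(9\), or it lies inside \(X\) and both ends satisfy \(u'_v+\gamma_v\ge10\). These edges therefore contribute \(1/n\) each, up to a constant factor in total.

Add \(13\) to the outer costs that meet \(X\). This keeps their slacks nonnegative and changes their joint density by a constant factor. The remaining unused edges lie inside \(X\) or meet a low vertex. They all have nonnegative slack with probability at least
\[
 \tfrac12\exp\Bigl\{-\frac{|X|}n\sum_w(13+u_w^++\gamma_w)\Bigr\},
\]
which is the reciprocal of a polylogarithm. Integrating over \(E\) proves the lemma.
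\end{proof}

\subsection{The primal solution}

Let \(L\) be a polylogarithm. The exponent of \(\lambda\) will not depend on \(L\), and once \(\lambda\) is final we take \(L=\lambda^6\). Put
\[
 N_0=\lceil L\sqrt n\rceil,\qquad \ell=\lceil n^{0.15}\rceil ,
\]
and \emph{mark} a uniformly random set of \(N_0\) vertices. A \emph{defect} is a subtour with no marked vertex, or a half-cycle of length at most \(\sqrt n/L\). Let \(Q\) be the set of vertices on defects. A vertex of \(V_{1/2}\) is \emph{linked} if the used path starting there has length at most \(2\ell\).

\begin{lemma}[Cycles of the relaxation]\label{lem:primal}
The following hold whp.
\begin{enumerate}
\item[(a)] There are at most \(\lambda\) subtours and half-cycles. Moreover \(|V_{1/2}|\le\lambda\sqrt n\) and \(|Q|\le\lambda\sqrt n/L\).
\item[(b)] Every subtour of length at most \(2\ell\) is a defect. All but \(o(N_0)\) marks are at used distance more than \(2\ell\) from \(V_{1/2}\) and from the other marks.
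\item[(c)] There are \(\tO(\ell)\) linked vertices, and no two are within distance two on a half-cycle. Every used path starting on a defect half-cycle has length more than five.
\end{enumerate}
\end{lemma}

\begin{proof}
Let \(\Phi_x\) be the frame with \(W=V_{1/2}\), the half-edges tight, and no bonuses. The incidence matrix of an odd cycle has determinant \(\pm2\). Hence a given \(x\) with \(k\) half-cycles is optimal with probability \(2^k\nu(\Phi_x)\). Its probability of being optimal on \(\G\) is at most \(2^k\nu^\circ(\Phi_x)\).

\medskip\noindent\emph{Half-cycles.}
Let \(k_l\) count the half-cycles with length in \([l,2l)\), for dyadic \(l\). Three such cycles can be merged into one, by exchanging three half-edges for unused edges, in \(\Omega(l^3)\) ways. A merged cycle can be split back in \(O(l^3)\) ways. Lemma~\ref{lem:local} gives
\[
 \E[k_l(k_l-1)(k_l-2);\G]\le C\lambda\max_j\E k_j .
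\]
By Jensen's inequality, \(\max_j\E k_j\le C\lambda\).

For the total length we use identity \eqref{eq:armsum} below, whose proof does not depend on this lemma. From a half-cycle of length \(l\ge20\), cut out a path with an even number of vertices and close up the remainder. Declare the edges of the path alternately used and unused, and attach its last vertex to the remaining cycle by a tight unused edge. There are \(\Omega(l^3)\) choices. The result is a new \(x\) together with an arm of sign \(-1\), in the sense of Section~\ref{sec:arms}. Signs of tight edges do not affect \(\nu\) in the absence of bonuses, so this is a local change, and it preserves \(e(\Phi)\). It can be reversed in \(O(l)\) ways. Summing \eqref{eq:armsum} over the \(n\) possible starts of the arm shows that the expected sum of the squared lengths of these half-cycles, on \(\G\), is \(O(\lambda n)\).

\medskip\noindent\emph{Used edges.}
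Reveal the half-edges and at most \(n/10\) used edges, and let \(v\) have an unrevealed used edge. If that edge is \(vt\), exchange \(vt,ww'\) for \(vw,tw'\), where \(ww'\) is an unrevealed used edge far from \(v\) and \(t\) in the support of \(x\). There are \(\Omega(n)\) choices and \(O(1)\) inverses. Thus, for each \(t\), the edge \(vt\) is used with conditional probability at most \(\lambda/n\).

Following used edges from a vertex, we see that the expected number of vertices on subtours of a given length \(l\le n/10\) is at most \(\lambda\). Such a subtour is unmarked with probability at most \(e^{-lN_0/n}\). Markov's inequality now gives (a), after enlarging \(\lambda\), and (b). A vertex of \(V_{1/2}\) is linked with conditional probability \(\tO(\ell/\sqrt n)\), and linked to a specified vertex with probability \(\tO(\ell/n)\). The expected number of nearby linked pairs is therefore \(\tO(\ell^2/\sqrt n)=o(1)\). The last statement of (c) fails with probability \(O(\lambda^3/L)+o(1)\).
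\end{proof}

From now on we work on the event of Lemma~\ref{lem:primal}.

\section{Dual charts and their exploration}\label{sec:chart}

We construct a sequence of frames starting from \(\Phi_x\). The \emph{face} of a frame is the set of \(u\) whose slack is zero on \(B\) and nonnegative elsewhere. Our faces will be nested sets of potentials, on each of which \(u_W\) is constant.

Some bonuses will be chosen by optimization, and we regard them as extra variables. Almost surely, the constraints that hold with equality at any one point are linearly independent in \(u\) and these variables. A dependence would impose one of finitely many nontrivial affine equations on the costs. We refer to this fact as \emph{genericity}.

\subsection{Arms}\label{sec:arms}

An \emph{arm} from \(v\) with sign \(s\) is empty if \(v\in W\). Otherwise it consists of distinct vertices \(v=v_0,\ldots,v_k\) outside \(W\), followed by an \emph{end} \(v_{k+1}\). The edge \(v_iv_{i+1}\) has sign \((-1)^is\), and the end either lies in \(W\) or closes an odd cycle.

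Add the constraints along an arm, counting twice those before the cycle if there is one. This bounds \(su_v\) from above, with equality exactly when the arm has zero slack. Conversely, some arm has zero slack at any maximizer of \(su_v\) on the face. Otherwise the alternating zero-slack walks that leave \(v\) with sign \(s\) would avoid \(W\) and reach no vertex with both parities. Moving \(u\) by \(\pm\varepsilon\) on the vertices reached would then increase \(su_v\). By genericity the zero-slack arm is unique, up to the direction of its cycle, which we choose by a fair coin.

A \emph{vertex step} adds the vertices of this arm to \(W\) and its edges to \(B\). The map from the new potentials to the new tight costs has Jacobian \(1\), or \(2\) if there is a cycle. The coin cancels the factor \(2\). Therefore, summing over all arms \(A\) with a given start and sign,
\begin{equation}\label{eq:armsum}
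 \sum_A\nu(\Phi+A)=\nu(\Phi),\qquad
 \sum_A\nu^\circ(\Phi+A)\ge\nu^\circ(\Phi).
\end{equation}
A \emph{random vertex step} has sign \(+1\) and a uniformly random start.

\subsection{Bonuses and the exact density}

A \emph{bonus step} is specified by a vertex set \(S\) and a \emph{cap} \(\delta\in(0,\infty]\). Either \(S\subset W\) or \(S\cap W=\emptyset\). In the first case, add \(z\) to the bonus of every nontight edge, once for each end in \(S\). In the second case, do this only for unused edges. Take the largest \(z\le\delta\) for which the face is nonempty. If \(z=\delta\), the step is \emph{capped} and is complete.

Otherwise some edge that received the bonus has zero slack throughout the new face. Choose uniformly a pair \((q,e)\), where \(e=qa\) is such an edge and \(q\in S\). We call \(e\) the \emph{selected edge}. Temporarily delete its constraint, make vertex steps from \(q\) and then from \(a\), both with sign \(-s_e\), and add \(e\) to \(B\).

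To justify this, note that \(e\) and any two such arms contain a \emph{circuit} through \(e\). By this we mean a minimal positive combination of constraints in which the previously unfixed potentials cancel. If the second arm meets the first, follow the first forwards or backwards, whichever preserves alternation. In all other cases take both arms. The circuit is an alternating even cycle, or an alternating path each end of which lies in the old \(W\) or on an odd cycle. Its multiplicities can be scaled to lie in \(\{1,2\}\). The circuit shows that the two vertex steps maximize \(r_e\), so \(e\) ends with zero slack. Conversely, if such a structure has zero slack at a feasible point, its circuit certifies that \(z\) is maximal.

A \emph{run} is an adaptively chosen sequence of steps. Its \emph{record} \(T\) lists \(x\), the marks and all combinatorial outcomes, but no numerical potentials or uncapped bonuses. Let \(z\) be the vector of uncapped bonuses, and let \(\Phi_T(z)\) be the final frame.

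\begin{lemma}[Charts]\label{lem:chart}
We have
\[
 \Pp(T)=\pi(T)\int\nu(\Phi_T(z))\dd z,
\]
where each bonus ranges from zero to its cap. The factor \(\pi(T)\) is the product of the probabilities of the marks and random starts, a factor \(2\) for each half-cycle, and a factor in \([1/C,C]\) for each uncapped bonus step.
\end{lemma}

\begin{proof}
By the certificates above, \(T\) occurs exactly when the random choices agree with it and, for some \(z\), the face of \(\Phi_T(z)\) is nonempty. Change variables from \((c_e)_{e\in B}\) to \((u_W,z)\). The derivative is block triangular, with one block for each step. For an uncapped bonus step, the two arms have determinant \(\pm1\), \(\pm2\) or \(\pm4\). Eliminating their potentials leaves the coefficient of the new bonus in the circuit. This is within a constant factor of the number of eligible pairs \((q,e)\), which cancels against the probability of the selected pair.
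\end{proof}

We use only runs with at most \(2n^{0.9}\) arms, and we stop if \(|W|\) reaches \(n^{0.98}\). Finite caps will total at most \(1\) at each vertex. An infinite cap is used only on a defect that no arm has touched. By Lemma~\ref{lem:good}, all points of the face are then moderate on \(\G\). Hence \(\Pp(T,\G)\) is bounded by the same integral with \(\nu^\circ\) in place of \(\nu\).

\subsection{Almost uniform moves}

Reveal each arm edge by edge. In an uncapped bonus step, reveal first \(q\) and \(s_e\), then the arm from \(q\), then \(a\), and finally the arm from \(a\). A \emph{move} reveals the far end, or \emph{target}, of an unused edge. An unused selected edge counts as a move.

\begin{proposition}[Exploration]\label{prop:explore}
At every regular history the following hold.
\begin{enumerate}
\item[(a)] A move from \(v\) has any given target with probability at most \(\lambda/n\). Each possible end of the arm that is not yet joined to \(v\) by a tight or used edge is the target with probability at least \(1/(\lambda n)\).
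\item[(b)] A bonus step at one vertex with cap \(\delta\le1\) is uncapped with probability at most \(\lambda\delta\). If the vertex is fixed, then with probability at least \(\delta/\lambda\) the step is uncapped and selects an unused edge.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let \(\mathcal H\) be the history and \(\Pi\) the unfinished arm, which is empty if the move is a selected edge. Let \(\Phi\) be the frame in which all revealed vertices are fixed and all revealed edges are tight. Put \(M=\pi\int\nu^\circ(\Phi)\dd z\), where \(\pi\) collects the factors determined before the current step.

A completion of the step consists of an edge \(vt\) and an arm from \(t\) relative to \(\Phi\). If \(\Pi\) is the first arm of a bonus step, the completion also contains an unused selected edge \(qa\) and an arm from \(a\). Call \(vt\) and \(qa\) the \emph{connectors}.

Replace the cost of each connector by an arbitrary larger value. This multiplies its weight \(\varphi(\theta)\) by \(n\) and turns the remaining arms into outcomes of vertex steps in \(\Phi\). If the original costs lie in \(\G\), every extension in \(\Phi\) is moderate, because Lemma~\ref{lem:good} allows two exceptions. Summing over the arms and over \(a\) gives
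\begin{equation}\label{eq:upper}
 \Pp(\mathcal H,\text{ target }t,\ \G)\le CM/n\qquad\text{for every }t .
\end{equation}

We claim that
\begin{equation}\label{eq:lower}
 \Pp(\mathcal H,\text{ target }t)\ge M/(C\lambda n)
\end{equation}
if \(t\) is a possible end as in the statement, or if \(t\) is at used distance at least two from the fixed vertices of \(\Phi\). Make a vertex step in \(\Phi\) from \(t\). If required, make another from any of the at least \(n/2\) vertices \(a\) for which \(qa\) is still unused and nontight. By \eqref{eq:armsum}, this loses none of the mass \(M\). Making the connectors tight is a local change, costing one factor \(n\) each and one factor \(\lambda\). The result is a valid completion unless the arm from \(t\) ends on \(\Pi\) and closes an even cycle.

In that case we repair it within the same local change. Let \(w\) be the vertex of \(\Pi\), at or just after the offending end, whose outgoing edge is unused. Delete the last unused edge of the arm and the used edge after it, if there is one. Continue instead through a fresh used edge, and from there by an unused edge to \(w\). This closes an odd cycle. If the second arm ended at the discarded vertex, prolong it by one edge. The repair raises \(e(\Phi)\) by one, has \(\Omega(n)\) choices, and has \(O(1)\) inverses. This proves \eqref{eq:lower}.

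Summing over \(t\) gives \(M/(C\lambda)\le\Pp(\mathcal H)\) and \(\Pp(\mathcal H,\G)\le CM\). Together with regularity, \eqref{eq:upper} and \eqref{eq:lower} now give (a).

(b) Compare the frame of an uncapped outcome with the frame that has the same arms, no new bonus, and the selected edge nontight. These differ by a local change in either direction. The value of \(e(\Phi)\) differs by one for each of the \(\Theta(n)\) unused choices of the selected edge. It is unchanged for the at most two used choices. Integrate the new bonus over \([0,\delta]\) and apply \eqref{eq:armsum}.
\end{proof}

\begin{lemma}[Growth]\label{lem:growth}
Whp, throughout a run, every arm has at most \(\lambda\sqrt n\) edges, and after \(k\) arms \(|W|\le\lambda\sqrt{n(k+1)}\). After \(k\ge\lambda\) random vertex steps, \(|W|\ge\sqrt{nk}/\lambda\).
\end{lemma}

\begin{proof}
Suppose that between \(m\) and \(2m\) vertices have been fixed or revealed, where \(m\ge\sqrt n\). At least \(m/2-5\) of them are possible ends to which Proposition~\ref{prop:explore}(a) applies. So each move ends its arm with probability \(\Omega(m/(\lambda n))\). On the other hand, an arm can end at a move, or at the used edge after it, only if the target is within used distance one of these vertices. This has probability \(O(\lambda m/n)\). Every second edge of an arm is a move, and a random start is unfixed with probability at least \(1/2\). Chernoff bounds on the dyadic ranges of \(m\) give all three claims, after enlarging \(\lambda\).
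\end{proof}

\section{A kernel for the near-optimal solutions}\label{sec:kernel}

\subsection{Charging the defects}

The \emph{initial run} makes one bonus step with infinite cap on each defect, in order of least vertex. It is abandoned if a move enters \(N_2(Q)\). Its nonempty arms are called \emph{stems}. A defect half-cycle has one stem and a defect subtour has two. Write \(z_S\) for the bonus of the defect \(S\), and set
\[
 \LB=c(x)+\sum_{S\text{ half-cycle}}z_S+2\sum_{S\text{ subtour}}z_S .
\]
Call a \(2\)-factor \emph{admissible} if it contains no defect subtour. Every tour is admissible.

\begin{lemma}[Initial run]\label{lem:initial}
Whp the initial run is completed and every stem has at least \(\sqrt n/L\) edges. In that case, for every admissible \(F\) and every \(u\) in the resulting face,
\begin{equation}\label{eq:LB}
 c(F)\ge\LB+\sum_er_e(u)\,|F_e-x_e| .
\end{equation}
The same bound holds for every fractional \(2\)-factor that satisfies the subtour and blossom inequalities.
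\end{lemma}

\begin{proof}
There are at most \(2\lambda\) stems, and hence \(O(\lambda^{3/2}\sqrt n)\) moves. By Proposition~\ref{prop:explore}, some move enters \(N_2(Q)\) with probability \(O(\lambda^{7/2}/L)\). The same bound holds for the event that some stem ends within \(\sqrt n/L\) edges; Lemma~\ref{lem:primal}(c) excludes an immediate end after a used selected edge.

An admissible \(F\) has at least two unused edges leaving each defect subtour. It also differs from \(x\) on an edge leaving each defect half-cycle, since an odd cycle has no perfect matching. For fractional \(F\), the corresponding statements are a subtour inequality and the blossom inequality whose teeth are the used edges leaving the half-cycle. Substitute \(|c_e-u_a-u_b|=\zeta_e+r_e\) in \eqref{eq:excess}.
\end{proof}

\subsection{The geometry of a short run}

A \emph{short run} is the initial run followed by random vertex steps and by bonus steps at single fixed vertices. It has \(\tO(1)\) arms in total, caps \(\tO(n^{-1/2})\), and \(\tO(1)\) bonus steps at any one vertex.

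A \emph{segment} is a maximal path or cycle in \((W,B)\) whose interior vertices have degree two. A vertex of \(W\) is \emph{plain} if it has degree two and the \(\ell\) vertices that follow it along its nontight used edge lie outside \(W\cup Q\).

\begin{lemma}[Short runs]\label{lem:short}
After a short run, the following hold whp. Here \(F\) denotes any \(2\)-factor that agrees with \(x\) outside \(B\).
\begin{enumerate}
\item[(a)] The graph \((W,B)\) has \(\tO(\sqrt n)\) vertices, maximum degree at most three, and \(\tO(1)\) segments. The factor \(F\) contains every second edge of each segment. A segment has length at least \(\sqrt n/\tO(1)\), unless it is a whole half-cycle on which all such \(F\) agree.
\item[(b)] All but \(n^{0.16}\) vertices of \(W\) are plain. Each subtour of length at most \(\ell\) has exactly one tight edge.
\item[(c)] Every cycle of \(F\) other than a defect subtour contains a used path with \(\ell\) vertices outside \(Q\).
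\end{enumerate}
\end{lemma}

\begin{proof}
There are \(\tO(\sqrt n)\) moves. Call a move \emph{close} if its target lies in \(Q\) or within used distance \(2\ell\) of a vertex fixed or revealed earlier. A move is close with conditional probability \(\tO(\ell/\sqrt n)\). Since \(\ell^2=n^{0.3+o(1)}\), whp:
\begin{itemize}
\item there are \(\tO(\ell)\) close moves, and no two are consecutive;
\item neither a selected edge nor the first move of an arm is close;
\item no move has its two ends within used distance \(2\ell\) of each other;
\item no move enters a subtour of length at most \(\ell\), and no later bonus step on such a subtour is uncapped.
\end{itemize}
Each close move, linked vertex or arm accounts for \(O(1)\) vertices that are not plain. This proves (b).

For (a), let \(h\le\sqrt n/L\). At each time consider the vertices that lie on half-cycles shorter than \(h\), or within distance \(h\), in the graph revealed so far, of a vertex of degree other than two. There are \(\tO(h)\) of them. With probability \(1-\tO(h/\sqrt n)\), no move or random start comes within used distance one of this set, and no later bonus step in it is uncapped. Also, whp no later bonus step is uncapped at a vertex joined to \(W\) by a nontight used edge, since there are at most \(n^{0.16}\) such vertices. Take \(\sqrt n/h\) to be a large polylogarithm. Then vertices of degree other than two are at mutual distance at least \(h\), degrees are at most three, and the only short segments are half-cycles with one branch vertex. Parity determines \(F\) on those. A vertex of degree two has two half-edges, or one used and one unused tight edge, so \(F\) contains exactly one of its tight edges.

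Suppose a cycle violates (c). Each of its maximal used paths then has at most \(\ell+1\) vertices or lies on a defect subtour. By Lemma~\ref{lem:primal}(b), the cycle is not a subtour. If it had no unused edge, it would contain a run of one or two half-edges between two linked vertices, contrary to Lemma~\ref{lem:primal}(c).

So let \(vt\) be its last revealed unused edge, with target \(t\). Following the cycle from \(t\) shows that this move is close. It is therefore preceded, in its arm, by a move to some vertex \(t'\) and by the used edge \(t'v\). In the other direction the cycle leaves \(v\) along a used path, which ends at a vertex \(w\in W\). If that path is the single edge \(vt'\), then \(F\) contains three consecutive edges of the arm, and both \(v\) and \(t'\) have degree three. This contradicts the spacing just proved. Otherwise either the move to \(t'\) is close as well, or \(w=t\) is within used distance \(2\ell\) of \(v\). Both have been excluded.
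\end{proof}

\subsection{Closing the kernel}

Let \(\delta\sqrt n\) be a polylogarithm. The \emph{kernel run} with margin \(\delta\) begins with the initial run. It then makes polylogarithmically many random vertex steps, enough for Lemma~\ref{lem:growth} to give
\begin{equation}\label{eq:big}
 |W|\ge\lambda^6n\delta .
\end{equation}
Finally it treats each fixed vertex in turn, including those added along the way. At that vertex it repeats bonus steps with cap \(\delta\) until one is capped.

\begin{proposition}[Kernel]\label{prop:kernel}
Whp the kernel run is short, and every admissible \(F\) with \(c(F)<\LB+\delta\) agrees with \(x\) outside \(B\).
\end{proposition}

\begin{proof}
When \(k\) arms have been made, at most \(|W|+k\) bonus steps have been taken. By Proposition~\ref{prop:explore}(b) and Lemma~\ref{lem:growth},
\[
 k\le\tO(1)+2\lambda\delta\bigl(\lambda\sqrt{n(k+1)}+k\bigr).
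\]
Hence \(k=\tO(1)\) throughout.

At the end, every nontight edge meeting \(W\) has received a further bonus of at least \(\delta\). By \eqref{eq:LB}, \(F\) agrees with \(x\) on these edges. If \(F\) differs from \(x\) away from \(W\), that difference contains a circuit \(Z\) disjoint from \(W\). It is an alternating even cycle, or two odd cycles joined by a path of length possibly zero. Its multiplicities \(\mu_e\in\{1,2\}\) satisfy \(\sum\mu_er_e\le2\delta\). Call such a circuit \emph{cheap}. We show that whp none exists.

\medskip\noindent\emph{Insulating a circuit.}
Suppose first that \(Z\) has \(l\le1/\delta\) edges. Let \(X\) be its vertex set and put \(\eta=100\delta\). Raise each cost on \(Z\) by \(\eta\) for every end in \(X\), and each other unused cost by \(2\eta\) for every end in \(X\). Raising \(u\) by \(\eta\) on \(X\) preserves the slacks on \(Z\) and gives every other edge at \(X\) slack at least \(\eta\). So the record is unchanged. The density of the costs changes by a bounded factor, because \(\eta|X|=O(1)\).

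For the shifted costs, make one more bonus step, with cap \(3\delta\), at a vertex \(q\) of degree two in \(Z\). The circuit \(Z\) bounds the new bonus by \(2\delta\). Every edge on the circuit of this step therefore had slack at most \(16\delta<\eta\). That circuit passes through \(q\) and uses only edges of \(Z\) at \(X\), so it equals \(Z\). Consequently, given the record, the expected number of cheap circuits with \(l\) edges is at most
\begin{equation}\label{eq:cheap}
 \frac Cl\sum_{q\notin W}\Pp(\text{the step at \(q\) has a circuit with \(l\) edges, disjoint from }W).
\end{equation}

\medskip\noindent\emph{Counting.}
The step is uncapped with probability \(O(\lambda\delta)\). Put \(l_*=\lambda n/|W|\le\lambda^{-5}/\delta\). Each move ends its arm with probability at least \(1/(2l_*)\), so the two arms last for \(l\) edges at a cost of a factor \(Ce^{-l/(5l_*)}\). For an even cycle there are \(O(l)\) ways to divide it between the arms, and one move must hit a specified set of bounded size. For two odd cycles there are \(O(l^3)\) shapes, and two moves must do so. Summing \eqref{eq:cheap} over \(l\) gives at most
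\[
 C\lambda^3\delta\sum_l\Bigl(1+\frac{l^2}n\Bigr)e^{-l/(5l_*)}
 =O(\lambda^3\delta l_*)=o(1).
\]
Irregular histories add only \(O(n^{-80})\).

A cheap circuit with more than \(1/\delta\) edges contains a path with \(\lfloor1/(4\delta)\rfloor\) edges whose interior vertices have degree two in the circuit. Apply the same shift with \(X\) equal to these interior vertices, and let \(q\) be the first of them. The circuit of the step at \(q\) then contains the path, and determines it up to two choices. The probability of arms this long is \(e^{-\Omega(\lambda^5)}\), which can be summed over \(q\).
\end{proof}

\section{A uniform pairing outside the kernel}\label{sec:pairing}

\subsection{Terminals}

For the analysis only, continue a short run by \(\lceil n^{0.9}\rceil\) random vertex steps. A start \(v\) of one of these steps is \emph{clean} if it is unmarked, lies outside \(Q\), was unfixed when chosen, and at the end has no other fixed vertex within used distance two. A clean start is a \emph{terminal} if \(u_v\ge0\) and both of its used edges cost at least \(u_v\).

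\begin{lemma}[Terminals are dense]\label{lem:terminals}
Whp every used path with \(\ell\) vertices outside \(Q\) contains a terminal.
\end{lemma}

\begin{proof}
There are at most \(n\) such paths; fix one. The extended run makes \(\tO(n^{0.95})\) moves. Proposition~\ref{prop:explore} and Chernoff bounds give the following with probability \(1-n^{-2}\). Only \(\tO(n^{0.1})\) vertices on or next to the path are marked or ever fixed. Hence \(\Theta(n^{0.05})\) starts fall on the path and are, when chosen, unmarked and at used distance at least three from all fixed vertices. Only \(\tO(1)\) later moves or starts come within used distance three of them. So the path contains \(s\ge n^{0.04}\) clean starts.

Condition on the record, and choose \(50\) of these starts. Run the proof of Lemma~\ref{lem:local} with \(\Phi'=\Phi\), taking \(X\) to consist of the chosen starts and their used neighbours. The new potentials on \(X\) are at least \(10\). We may therefore require each used edge at a chosen start \(v\) to have cost in \([u'_v,u'_v+1]\), which makes \(v\) a terminal. Whether the other clean starts are terminals depends only on the outer variables. Thus the probability that \(\G\) holds and the path has no terminal is at most \(\lambda\) times the probability that its terminals are exactly the chosen \(50\). These last events are disjoint, so the former probability is at most \(\lambda/\binom s{50}=\tO(n^{-2})\).
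\end{proof}

\subsection{Reassigning the ports}

The used neighbours of terminals are called \emph{ports}. Each terminal pairs its two ports. Let \(B'\) be a set of tight edges of the short run that contains all half-edges. We assume that the rules for the run and for \(B'\) depend on \(x\) only through its defects and its tight edges. This will hold in both applications.

A port is \emph{active} if its used path, followed away from its terminal, meets a mark or a vertex of \(B'\) before the next terminal. Let \(m\) be the number of active ports. Passing through terminals and through the paths between inactive ports defines a perfect matching \(\sigma\) of the active ports.

Let \(F\) be admissible and agree with \(x\) outside \(B'\). Deleting the terminals from \(F\) leaves paths, which define a second perfect matching \(\pi_F\) of the active ports. By Lemmas~\ref{lem:short}(c) and~\ref{lem:terminals}, whp, simultaneously for all such \(F\),
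\begin{equation}\label{eq:tour}
 F\text{ is a tour}\quad\Longleftrightarrow\quad\pi_F\cup\sigma\text{ is a single cycle}.
\end{equation}

\begin{proposition}[Pairing law]\label{prop:pairing}
There is a \(\sigma\)-field that determines \(B'\), its costs, the defects, the active ports and all the matchings \(\pi_F\), and has the following property. Whp, \(m\ge N_0\) and the conditional law of \(\sigma\) is at most \(C\sqrt{m/N_0}\) times the uniform law.
\end{proposition}

\begin{proof}
Use the coordinates of Lemma~\ref{lem:chart}. For a port \(b\) at the terminal \(v\), put \(t_b=c_{vb}-u_v\ge0\). Call an unused edge between a terminal and a port \emph{forbidden} if it costs at most \(\log^3n\). Condition on the sets of terminals and ports, the defects, the numbers \(t_b\), the forbidden edges and their costs, and all data not involving edges between terminals and ports. What remains is the assignment of two ports to each terminal, together with some costs exceeding \(\log^3n\).

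Assigning \(b\) to a terminal \(w\), at cost \(t_b+u_w\ge0\), imposes the constraint \(u_b\ge t_b\) whichever \(w\) is chosen. So a moderate extension for one assignment is an extension for all of them. The sum of these costs does not depend on the assignment, and neither does their joint density. The tight edges, the factor \(\pi(T)\) and the set of terminals are also unchanged. Hence the assignment is uniform among those that use no forbidden edge and create no new unmarked subtour.

A forbidden edge gives two random starts joined by a path of two edges of cost at most \(\log^3n\). By Lemma~\ref{lem:good}, whp there are \(\tO(n^{0.8})\) forbidden edges. There are at least \(n^{0.85}/3\) terminals. So, for any fixed pairing of the ports, all but a fraction \(o(1)\) of the ways to allot terminals to the pairs avoid forbidden edges.

Now let the pairing of all ports be uniform. Then \(\sigma\) is uniform. By symmetry among the active ports, it is independent of the event that the inactive ports close no cycle. It remains to condition on the absence of unmarked subtours through active ports. The used paths of \(x\) pair up these ports; pair arbitrarily those that lead to \(V_{1/2}\). By Lemma~\ref{lem:primal}(b), at least \(N_0/2\) of the \(m/2\) pairs carry a mark. Exposing \(\sigma\) at the unmarked pairs one at a time, every cycle contains a marked pair with probability at least
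\[
 \prod_{N_0/2<i\le m/2}\Bigl(1-\frac1{2i-1}\Bigr)\ge c\sqrt{N_0/m}. \qedhere
\]
\end{proof}

\begin{corollary}\label{cor:cycles}
Whp \(x\) has at most \(\log n\) subtours of length at least \(\ell\).
\end{corollary}

\begin{proof}
Construct terminals directly from \(\Phi_x\), with no marks, no defects and no bonus steps. The two proofs above show that every such subtour contains a terminal, and that the pairing of all ports is within \(o(1)\) of uniform. Under a uniform pairing, the number of cycles is dominated by a sum of independent indicators with means \(1/(2i-1)\), \(i\le n\).
\end{proof}

\section{Tours in a randomly paired family}\label{sec:family}

In this section the only randomness in the instance is a uniform pairing. Fix a polylogarithm \(\rho\). A \emph{paired family} consists of a set of \(m\) points with \(\sqrt n\le m\le\rho\sqrt n\), a linearly ordered set \(\Y\subset\{0,1\}^d\) with \(d\le\rho\), a probability vector \((w_0,\ldots,w_d)\), and a perfect matching \(\pi_y\) of the points for each \(y\in\Y\). We put \(y_0=0\) and require the following.
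\begin{itemize}
\item All but \(n^{0.17}\) pairs of \(\pi_y\) are assigned a \emph{type} \(i\in\{0,\ldots,d\}\). A pair of \(\pi_y\) of type \(i\) belongs to \(\pi_{y'}\) exactly when \(y'_i=y_i\).
\item The number of pairs of type \(i\) in \(\pi_y\) is within \(n^{0.17}\) of \(w_im/2\).
\item If \(y_i\) is not constant on \(\Y\), then \(w_i\ge1/\rho\).
\end{itemize}
Let \(\sigma\) be a uniform perfect matching of the points. Call \(y\) a \emph{tour} if \(\pi_y\cup\sigma\) is a single cycle.

\subsection{Revealing the pairing}

Reveal the pairs of \(\sigma\) in uniformly random order. At \emph{stage} \(N\) there are \(N\) unrevealed points. The revealed pairs and \(\pi_y\) then form \(N/2\) paths, the \emph{\(y\)-paths}, and possibly some cycles. We call \(y\) \emph{alive} if there is no cycle.

Fix a constant \(D\). Let \(N_1\) be the least even integer above \(m/(\rho\log^Dn)\), and put \(G=\lceil\rho\log^{D+1}n\rceil\). For \(N\ge N_1\), define a random \emph{block} \(\beta_N\) of types as follows. Take \(g\ge1\) geometric with parameter \(N/m\). If \(g\le G\), the block is the set of values of \(g\) independent samples from \(w\). Otherwise it is empty.

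A path is \emph{ordinary} if it has at most \(G\) pairs of \(\pi_y\), all of them typed. An unrevealed point is \emph{exceptional} for \((y,y')\) if its \(y\)-path is not ordinary, or if its \(y\)-path and \(y'\)-path differ but have the same other end.

\begin{lemma}[Paths resemble blocks]\label{lem:paths}
With probability \(1-O(n^{-2})\), the following hold for all \(N\ge N_1\), all \(y,y'\in\Y\), and all sets \(A,A'\) of types.
\begin{enumerate}
\item[(a)] At most a fraction \(n^{-0.3}\) of the unrevealed points are exceptional for \((y,y')\).
\item[(b)] The fraction of \(y\)-paths that are ordinary, miss \(A\) and meet \(A'\) is at most
\[
 3\,\Pp(\beta_N\text{ misses }A\text{ and meets }A')+n^{-0.3}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Sample \(J=\lceil10\rho\log n\rceil\) unrevealed points with replacement. Follow the \(y\)-path and the \(y'\)-path of each for at most \(G\) pairs. Only \(\tO(1)\) points are exposed. Up to a conditional error \(\tO(1/N)\), each step therefore stops with probability \(N/m\), and otherwise jumps to a uniform point. With the same error, that point is not within distance two, in \(\pi_y\cup\pi_{y'}\), of an exposed point. If no such error occurs, two paths that separate have different ends.

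A uniform pair is untyped with probability \(O(n^{-0.33})\), and a path is longer than \(G\) with probability \(\tO(1/N)\). So, given the earlier samples, each sample is exceptional with probability at most \(n^{-0.32}\). It has the property in (b) with probability at most \(p+n^{-0.32}\), where \(p\) is the block probability. The \(J\)-th moments of the two fractions are bounded by the \(J\)-th powers of these quantities. Markov's inequality gives failure probability \(e^{-J}\), and there are at most \(m2^{4d+2}\) cases.
\end{proof}

The remaining stages are handled by a second moment. The next estimate is a variant of a theorem of Kim and Wormald \cite{KW}. It is proved in Appendix~\ref{app}.

\begin{lemma}[Two matchings]\label{lem:two}
A uniform perfect matching of \(N\) points forms a single cycle with a given one with probability \(p_N\ge N^{-1/2}\). If two given matchings share \(j\le N/4\) pairs, it does so with both with probability
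\[
 p_N^2\Bigl\{1+O\Bigl(\frac{j+\log^2N}N\Bigr)\Bigr\}.
\]
\end{lemma}

\begin{lemma}[Rank of the first tour]\label{lem:rank}
With probability \(1-O(\log^{-D}n)\), either fewer than \(n^{0.26}\) members are alive at stage \(N_1\), or one of the first \(\lceil n^{0.26}\rceil\) of them is a tour.
\end{lemma}

\begin{proof}
Contract the paths at stage \(N_1\). Two alive members differ in some coordinate \(i\), and
\[
 \Pp(\beta_{N_1}\ne\emptyset,\ i\notin\beta_{N_1})\le\frac{N_1}{mw_i}=O(\log^{-D}n).
\]
By Lemma~\ref{lem:paths}, their contracted matchings share a fraction \(O(\log^{-D}n)\) of their pairs. Since \(n^{0.26}p_{N_1}\ge n^{0.01}\), Lemma~\ref{lem:two} and Chebyshev's inequality finish the proof.
\end{proof}

\subsection{Existence of a tour}

\begin{proposition}[Cubes contain tours]\label{prop:exist}
If \(\Y=\{0,1\}^d\) and \(w_i\le\varepsilon\) for all \(0\le i\le d\), then there is no tour with probability
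\[
 O(\varepsilon\log^2n+\log^{-D}n).
\]
\end{proposition}

\begin{proof}
A \emph{pin} is a condition \(y_i=b\), where \(i\) has law \(w\) and \(b\) is a fair bit. For \(\mathcal A\subset\Y\), let \(\mathcal C\) be the set of members of \(\mathcal A\) that satisfy \(k\) independent pins, and put \(U(\mathcal A,k)=\Pp(\mathcal C\ne\emptyset)\). Let \(f(\mathcal C)\) be the total weight of the coordinates that are constant on \(\mathcal C\). Then
\[
 U(\mathcal A,k)-U(\mathcal A,k+1)=\tfrac12\E[f(\mathcal C);\,\mathcal C\ne\emptyset].
\]

Let \(\mathcal A_N\) be the alive set at stage \(N\). The next pair kills all of a nonempty \(\mathcal C\subset\mathcal A_N\) only if it joins the ends of a path for every member. Fix \(y\in\mathcal C\) and, for each nonconstant coordinate, a member that differs from \(y\) there. The \(y\)-path in question must miss all nonconstant types, or be exceptional for one of these members. By Lemma~\ref{lem:paths}, this has probability at most \(\{3f(\mathcal C)+\tO(n^{-0.3})\}/(N-1)\). Hence
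\[
 \E U(\mathcal A_{N-2},k)\ge
 \Bigl(1-\frac6{N-1}\Bigr)\E U(\mathcal A_N,k)
 +\frac6{N-1}\E U(\mathcal A_N,k+1)-\frac{\tO(n^{-0.3})}N .
\]
Iterating gives \(\E U(\mathcal A_{N_1},k)\ge\E U(\Y,k+k')-n^{-1/4}\), where \(k'\) is a sum of independent indicators with mean \(O(\log\log n)\).

On the full cube, \(j\) pins are consistent unless one has \(i=0\) or two share a coordinate. So \(U(\Y,j)\ge1-\varepsilon j^2\). Take \(k=\lceil\log_2n\rceil+1\). Since \(U(\mathcal A,k)\le2^{-k}|\mathcal A|\), we have \(|\mathcal A_{N_1}|\ge n\) except with probability \(O(\varepsilon\log^2n+n^{-1/4})\). Now apply Lemma~\ref{lem:rank}.
\end{proof}

\subsection{Isolating the first tour}

All equations here are over \(\mathbb F_2\) and have a fair random bit as right side. The left side of a \emph{dense} equation is a uniform linear form in \(y\). For a \emph{sparse} equation, choose \(g\) uniformly from \(\{0,\ldots,G\}\), sample \(g\) coordinates with probabilities proportional to \(w_1,\ldots,w_d\), and keep each sample with probability \(1/2\). The left side is the sum of the coordinates kept. Put
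\[
 k_1=\lceil0.27\log_2n\rceil,\qquad k_2=\lceil2\log n/\log\log n\rceil .
\]
The \emph{random system} consists of \(k_1\) dense and \(k\) sparse equations, all independent, where \(k\) is uniform on \(\{0,\ldots,k_2\}\).

\begin{proposition}[Isolation]\label{prop:isolate}
There is a constant \(C_*=C_*(\rho,D)\) such that the following holds for all \(\sigma\) outside a set of probability \(O(\log^{-D}n)\). If a tour exists, then with probability at least \(n^{-C_*}\) the first tour \(y^*\) is the first member of \(\Y\) satisfying the random system.
\end{proposition}

\begin{proof}
\emph{Dense equations.}
By Lemma~\ref{lem:rank}, we may assume that at most \(n^{0.26}\) members alive at stage \(N_1\) precede \(y^*\). The left sides of the dense equations divide \(\Y\) into \(2^{k_1}\) cells. With probability at least \(1-n^{-0.01}\), the tour \(y^*\) is the first member of its cell alive at stage \(N_1\).

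\medskip\noindent\emph{Running time backwards.}
Fix the left sides and any one cell \(\mathcal C\); these are independent of \(\sigma\). If \(\mathcal C\) has a member alive at stage \(N_1\), we move from stage \(N_1\) back to stage \(m\), adding equations to \(\mathcal C\) so that its first alive member never changes. At stage \(m\) every member is alive.

Consider the passage from stage \(N-2\) to stage \(N\). Let \(y^0<y^1<\cdots\) be the members of \(\mathcal C\) alive at stage \(N\). Nothing is needed unless the pair revealed between these stages closes a \(y^0\)-path \(P\). Let \(A_i\) be the set of coordinates on which \(y^0,\ldots,y^i\) do not all agree. Declare \emph{failure} if an end of \(P\) is exceptional for \((y^0,y^i)\), for \(i=0\) or for one of the at most \(d\) indices with \(A_i\ne A_{i-1}\).

Otherwise, let \(i\) be least such that \(P\) meets \(A_i\). The members before \(y^i\) contain \(P\) and die, while \(y^i\) survives. Let \(\mathcal D_N\) be the law of an equation whose left side is a uniform linear form in the coordinates of the block \(\beta_N\). We add an equation drawn from \(\mathcal D_N\), conditioned on the following event \(E_i\): the block misses \(A_{i-1}\) and meets \(A_i\), and the equation holds for \(y^i\) but not for \(y^0\). This removes \(y^0,\ldots,y^{i-1}\) and keeps \(y^i\).

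\medskip\noindent\emph{The added equations have bounded density.}
Put \(p_i=\Pp(\beta_N\text{ misses }A_{i-1}\text{ and meets }A_i)\). The events \(E_i\) are disjoint and have probabilities \(p_i/4\). If \(A_i\ne A_{i-1}\), then \(p_i\ge N_1/(m\rho)\), by considering \(g=1\). By Lemma~\ref{lem:paths}, at most a fraction \(4p_i\) of the \(y^0\)-paths lead to the index \(i\).

Thus, for a fixed set \(\mathcal C\) and given the pairs revealed up to stage \(N\), a specified equation \(\mathcal E\) is added with probability at most
\[
 \frac{16\,\mathcal D_N(\mathcal E)}{N-1}.
\]
Failure has probability \(\tO(n^{-0.3})/N\). The rest of the backward procedure depends only on those earlier pairs and on the equations added. We may therefore condition successively. On the event of Lemma~\ref{lem:paths}, the probability that the first \(j\) additions are specified equations at specified stages is at most the product of the corresponding bounds.

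Put \(s=\sum_{N>N_1}16/(N-1)=O(\log\log n)\). Summing over equations and stages, at least \(k_2\) equations are added with probability at most \(s^{k_2}/k_2!\le n^{-1}\). Failure occurs with probability at most \(e^s\tO(n^{-0.3})=\tO(n^{-0.3})\). A union bound over the \(O(n^{0.27})\) cells leaves an error \(\tO(n^{-0.03})\).

\medskip\noindent\emph{Removing the conditioning.}
By Markov's inequality, for all \(\sigma\) outside a set of probability \(O(\log^{-D}n)\), the following has conditional probability at least \(1/2\). Started from the cell of \(y^*\), the procedure adds at most \(k_2\) equations and makes \(y^*\) the first solution.

Given \(\sigma\), the stage of each addition is determined by the cell and the previous additions. The law \(\mathcal D_N\) is at most \(G+1\) times the law of a sparse equation, and conditioning on \(E_i\) multiplies it by at most \(4m\rho/N_1\). The random system therefore succeeds with probability at least
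\[
 \frac{2^{-k_1}}{2(k_2+1)}\Bigl(\frac{N_1}{4m\rho(G+1)}\Bigr)^{k_2}\ge n^{-C_*}. \qedhere
\]
\end{proof}

\section{Completion of the proof}\label{sec:end}

We first connect the two preceding sections. Take a set of admissible \(2\)-factors that agree with \(x\) outside \(B'\). Encode each by one bit for every segment of \(B'\), recording which alternate edges it contains.

Suppose an edge of \(F\) in segment \(i\) has plain ends whose neighbours on the segment are plain too. By Lemma~\ref{lem:terminals}, it gives a pair of \(\pi_F\) that is present exactly when bit \(i\) has its current value. We assign this pair type \(i\). Marked paths that avoid \(B'\) give at most \(N_0\) pairs of type \(0\). By Lemma~\ref{lem:short}(b), only \(O(n^{0.16})\) pairs remain. So we obtain a paired family, with \(w_i\) proportional to the length of segment \(i\), whenever the nonconstant segments have length at least \(\sqrt n/\tO(1)\). Constant segments may be absorbed into type \(0\). By \eqref{eq:tour}, the two meanings of ``tour'' agree.

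\subsection{A tour close to the lower bound}

\begin{proposition}\label{prop:gap}
There is \(\delta=\tO(n^{-1/2})\) such that whp some tour costs less than \(\LB+\delta\).
\end{proposition}

\begin{proof}
\emph{Hosts.}
After the initial run, make \(K\) random vertex steps, where \(K\) is a large polylogarithm. Put \(h=\lfloor\lambda^{-3}\sqrt{n/K}\rfloor\), so that \(h\le\sqrt n/L\). By Proposition~\ref{prop:explore} and Lemma~\ref{lem:growth}, each new arm begins with \(h\) fresh vertices outside \(Q\) with probability \(1-O(1/\lambda)\). Call such an initial path a \emph{host}. Whp there are at least \(K/2\) hosts.

\medskip\noindent\emph{Requests.}
A \emph{request} is a pair of sets of fixed vertices, called its source and its destination. Each host makes one request. Its source consists of the vertices in the last third of the host whose outgoing edge is unused. Its destination consists of the vertices in the first third whose outgoing edge is used.

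With each stem associate those of its first \(h\) vertices that lie outside \(Q\) and have an unused outgoing edge. With each half-cycle that is not a defect associate \(h\) of its vertices. The number of these sets is even, because the number of half-cycles is even. Pair them up to form further requests. In all there are \(\tO(1)\) requests, and their sets are disjoint and have size at least \(h/10\).

Make one bonus step, with cap \(\Delta/\sqrt n\), at each source vertex. Here \(\Delta\) is a polylogarithm chosen after \(K\), and in this paragraph \(\tO\) does not depend on it. Whp \(\tO(\Delta)\) steps are uncapped, so \(|W\cup Q|=\tO(\sqrt{n\Delta})\) throughout. A step \emph{serves} its request if it produces an alternating path that avoids \(Q\), begins and ends with unused edges, and ends in the destination. The step selects an unused edge with probability at least \(\Delta/(\lambda\sqrt n)\). Given this, consider the first move whose target is within used distance one of \(Q\) or of a fixed or revealed vertex. By Proposition~\ref{prop:explore}(a), that target lies in the destination with probability at least \(h/\tO(\sqrt{n\Delta})\). Summed over a source, the conditional probabilities of serving the request are at least \(\sqrt\Delta/\tO(1)\). For \(\Delta\) large, whp every request is served. Choose one serving path for each.

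\medskip\noindent\emph{A cube of \(2\)-factors.}
Starting from \(x\), exchange used and unused edges along the following: the selected edge of each defect, each stem up to the point where its serving path is attached, and the serving paths between stems and half-cycles. Exactly one vertex of each half-cycle has now gained or lost an edge. Round that half-cycle in the unique way that restores the degrees. This gives an admissible \(2\)-factor.

Each host, together with its serving path, contains an alternating cycle of length at least \(h/3\). These cycles are disjoint from each other and from the edges already changed, so they can be flipped independently. Let \(B'\) consist of all the edges involved. They are all tight. Each defect bonus is paid exactly as often as in \(\LB\), and further bonuses occur only at the ends of serving paths. By \eqref{eq:excess}, every member of the cube costs at most \(\LB+\tO(n^{-1/2})\).

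By Lemma~\ref{lem:growth}, each cycle has length at most \(N_0\), and so does the constant part of \(B'\). Hence all \(w_i=O(N_0/m)\). By Propositions~\ref{prop:pairing} and~\ref{prop:exist}, the cube contains no tour with conditional probability
\[
 O\Bigl(\sqrt{\frac m{N_0}}\Bigl\{\frac{N_0}m\log^2n+\log^{-D}n\Bigr\}\Bigr).
\]
Finally, \(m\ge Kh/7\ge N_0\log^5n\) if \(K\) is large enough, while \(m/N_0=\tO(1)\). Choosing \(D\) last makes the bound \(o(1)\).
\end{proof}

\subsection{The algorithm}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:gap} for exponential costs]
Theorem~\ref{thm:gap} follows from Lemma~\ref{lem:initial} and Proposition~\ref{prop:gap}, on dividing the costs by \(n\). For Theorem~\ref{thm:main}, use the following algorithm.
\begin{enumerate}
\item Compute \(x\), choose the marks, and carry out the kernel run with the margin \(\delta\) of Proposition~\ref{prop:gap}. Let \(\Y\) be the set of admissible \(2\)-factors that agree with \(x\) outside \(B\). It is encoded by segments and is not listed.
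\item Round the costs on \(B\) to multiples of \(\varepsilon=n^{-C_*-8}\), where \(C_*\) is taken to be an integer. Add to each an independent uniform element of \(\varepsilon\{1,\ldots,n^{C_*+3}\}\). Order \(\Y\) by these perturbed costs, breaking ties lexicographically.
\item Repeat \(n^{C_*+1}\) times: draw the random system, with \(w_i\) proportional to segment length, and find its cheapest solution in \(\Y\).
\item Return the cheapest tour found.
\end{enumerate}
The algorithm gives up if the run is not short, if Lemma~\ref{lem:short}(a) fails, or if more than \(\log n\) defect subtours have two or more tight edges. By Proposition~\ref{prop:kernel}, Lemma~\ref{lem:short} and Corollary~\ref{cor:cycles}, whp it does not give up.

\medskip\noindent\emph{Running time.}
Step 1 solves polynomially many linear programs. For Step 3 we use the method of Mulmuley, Vazirani and Vazirani \cite{MVV}. Tutte's reduction \cite{Tutte} represents the \(2\)-factors that agree with \(x\) outside \(B\) by the perfect matchings of a graph of polynomial size, with one edge representing each edge of \(B\). The perturbed costs give polynomially bounded integer weights. Add independent weights of lower order on the whole graph. By the isolation lemma, any prescribed nonempty family of matchings then has a unique minimum with probability at least \(1/2\). The Pfaffian with entries \(\pm2^{\text{weight}}\) is a signed sum over all perfect matchings.

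The indicator of a parity equation is a linear combination of two products of edge signs. A defect subtour with one tight edge is avoided by deleting that edge. For any other defect subtour, the indicator of avoiding it is one minus the indicator of containing it. The latter is imposed by deleting the other edges at its vertices. Hence the signed sum over the solutions in \(\Y\) is a linear combination of \(2^{O(\log n)}\) Pfaffians. When the minimum is unique, the largest power of two dividing this sum gives its weight, and deleting edges one at a time identifies it. All of this takes polynomial time.

\medskip\noindent\emph{Correctness.}
Let \(H^*\) be the optimal tour. By Propositions~\ref{prop:kernel} and~\ref{prop:gap}, whp \(H^*\in\Y\). Condition on all costs but \(c_e\). The best tours with and without \(e\) are then within \(n^{-2}\) of each other with probability at most \(2n^{-3}\). So whp every other tour costs at least \(c(H^*)+n^{-2}\), and \(H^*\) is the first tour in the perturbed order.

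Apply Proposition~\ref{prop:pairing} with \(B'=B\), conditioning also on the perturbation. Its density bound is a polylogarithm that does not depend on \(D\). For \(D\) large, Proposition~\ref{prop:isolate} therefore shows that whp the random system has \(H^*\) as its first solution with probability at least \(n^{-C_*}\). By the isolation lemma, the cheapest solution is tied with probability at most \(n^{-C_*-1}\), averaged over the perturbation. So whp each repetition of Step 3 returns \(H^*\) with probability at least \(n^{-C_*}/4\), and one of the repetitions does.
\end{proof}

\subsection{Uniform costs and finite precision}

Let the original costs have density \(1+O(t)\) near zero, and multiply them by \(n\). Put \(\Lambda=\log^3n\). Replace every cost above \(\Lambda\) by \(\Lambda\) plus an independent exponential variable of mean \(n\). The law of one new cost has squared Hellinger distance \(O(\Lambda^3/n^3)\) from \(\varphi\). The whole new instance is therefore within \(o(1)\) of the exponential model in total variation.

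On \(\G\), the potentials and bonuses are \(O(\log^2n)\). So every replaced edge is unused and has slack at least \(\Lambda/2\), under both its old and its new cost. Thus \eqref{eq:LB} holds for both instances, and no tour of cost below \(\LB+\delta\) contains a replaced edge. Whp the two instances have the same optimal tour, and both theorems transfer.

Finally, every decision in Step 1 is determined by the signs of at most \(\exp(n^{O(1)})\) affine forms in the costs, whose coefficients have polynomially many bits. Since the costs have bounded densities, whp none of these signs changes when they are truncated to \(n^C\) bits, for \(C\) large. The algorithm therefore reads polynomially many bits and runs in polynomial time in the Turing model. \qed

\appendix

\section{The estimate for two matchings}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:two}]
Revealing the partner of one point and contracting gives \(p_N=\frac{N-2}{N-1}p_{N-2}\) and \(p_2=1\). Hence \(p_N\ge(N-1)^{-1/2}\).

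Let \(q\) be the joint probability divided by \(p_N^2\). It depends only on the cycle type of the union of the two given matchings, with a shared pair counted as a cycle. Reveal the partner of a point in a shortest cycle. If that cycle is a shared pair, it disappears, the rest of the type is unchanged, and
\begin{equation}\label{eq:q1}
 q=\frac{N-1}{N-2}\,q'.
\end{equation}
Otherwise
\begin{equation}\label{eq:q2}
 q=\bigl\{1-(N-2)^{-2}\bigr\}\,\E q',
\end{equation}
where the partner is uniform among the \(N-3\) points that close no cycle. Such a step creates at most two shared pairs, and creates any with probability \(O(1/N)\). By induction, \(q\le\prod_M\{1+O(M^{-2})\}\le C\) for types with no shared pair, and \(q\le C\sqrt N\) in general.

Follow this chain from a type with no shared pair, and let \(\kappa\) be the number of cycles. Initially \(\kappa\le N/4\). A partner in another cycle merges two cycles. A partner in the same cycle splits it exactly when the two points are at odd distance. So \(\kappa\) falls by one with probability at least \(1-1/\kappa\), and rises by one with probability at most \(1/(2\kappa)\). The birth-and-death chain with these rates is monotone and dominates \(\kappa\). It reaches \(1\) from \(N/4\) within \(0.3N\) steps, except with exponentially small probability. It stays at \(1\) with probability \(1/2\), and its return times have exponential tails.

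Hence two independent chains, started from any two types with no shared pair, are simultaneously single cycles at some time within \(3N/8\) steps, except with probability \(O(1/N)\). Up to that time, \(q\) and the product of the factors in \eqref{eq:q1} and \eqref{eq:q2} are bounded. Except with probability \(O(1/N)\), only \(O(\log N)\) shared pairs occur, and the product is \(1+O(\log N/N)\). So every type with no shared pair has
\[
 q=q_N^*+O(\log N/N),
\]
where \(q_N^*\) is the value for a single cycle. One application of \eqref{eq:q2} gives \(q_N^*=q_{N-2}^*+O(\log N/N)\).

If the second matching is uniform, the mean of \(q\) is exactly one, and the number of shared pairs has Poisson tails. Therefore \(q_N^*=1+O(\log^2N/N)\). Removing \(j\le N/4\) shared pairs by \eqref{eq:q1} contributes the factor \(1+O(j/N)\).
\end{proof}

\end{document}
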